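\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}

\begin{document}

\title[Filling area in arbitrary genus]
{Filling area of the circle and of spherical caps in arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}


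\begin{abstract}
We show that a Riemannian surface which fills the circle of length
$2\pi$ without shortcuts has area greater than $5.9$, whatever its
topology.  Gromov's conjectured value is $2\pi$, and the best earlier
bound known to us is about $5.5$.  We also prove the sharp filling
inequality, in every genus, for all spherical caps which occupy at
most two thirds of a hemisphere.  Both proofs use a barycentric
projection of the filling to the hemisphere.  The Jacobian of the
projection is governed by a single Fourier coefficient, which we
estimate by the Schwarz--Pick lemma.
\end{abstract}

\maketitle

\tableofcontents

\section{Fillings with handles: an introduction}
\label{intro}

Let $N$ be a closed curve equipped with a distance function $d$.
Following M.~Gromov \cite{Gr}, we call a compact connected Riemannian
surface $X$ a \emph{filling} of $(N,d)$ if $\partial X=N$ and
\[
\dist_X(a,b)\geq d(a,b)\qquad\text{for all } a,b\in N.
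\]
We do not require $X$ to be orientable.  Let $S^1=\R/2\pi\Z$ carry its
arclength distance.  The unit hemisphere is a filling of $S^1$, and
the filling area conjecture of \cite{Gr} says that it is a smallest
one.

\begin{conjecture}
\label{fac}
Every orientable filling of $S^1$ has area at least $2\pi$.
\end{conjecture}

For disks this follows from Pu's inequality \cite{Pu}.  V.~Bangert,
C.~Croke, S.~Ivanov and M.~Katz \cite{BCIK} extended Pu's inequality
to ovalless real hyperelliptic surfaces of even genus, and deduced the
conjecture for fillings of genus one.

Without an assumption on the genus or the conformal type, only weaker
bounds are available.  A pair of distance functions gives
$\pi^2/2\approx 4.93$, see \cite{Z1}.  L.~Chen, X.~Li and Y.~Zhong
\cite{CLZ} obtained $14\zeta(3)/\pi\approx5.357$, and $5.401$ in the
orientable case.  R.~Z\"ust \cite{Z2} obtained
$11\pi^2/20\approx5.428$ from an explicit calibration, and a bound
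exceeding $5.5$ from a linear program.  Our first result removes about
half of the gap between $5.5$ and $2\pi$.

\begin{theorem}
\label{main}
Every filling $X$ of $S^1$, of any genus, orientable or not, satisfies
\[
\area(X)>5.9 .
\]
\end{theorem}

Our second result is sharp.  By a \emph{cap} we mean a closed metric
ball in the unit sphere.  Its boundary circle is given the distance
function of the sphere.

\begin{theorem}
\label{caps}
Let $D$ be a cap of radius at most $\arccos\frac13\approx70.5^\circ$.
Then every filling $X$ of $\partial D$, of any genus, orientable or
not, satisfies
\[
\area(X)\geq\area(D).
\]
\end{theorem}

The same statement for the radius $90^\circ$ would contain
Conjecture~\ref{fac}.  Theorem~\ref{caps} gives the conjecture for the
following class of fillings, on whose genus and conformal type there
is no restriction.

\begin{corollary}
\label{collar}
Let $X$ be a filling of $S^1$ which agrees with the round hemisphere
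on a boundary collar of width $\arcsin\frac13\approx0.34$.  Then
$\area(X)\geq2\pi$.
\end{corollary}

\begin{remark}
We do not prove Conjecture~\ref{fac} in full.  Nor do we address the
relative Pu inequality conjectured in \cite{BCIK}, since our argument
needs a boundary circle.
\end{remark}

For fillings with a round collar, an estimate by $2\pi$ minus an error
term, of higher than first order in the distance to the hemisphere, is
proved in \cite{Z1}.  A comparison with a constant depending on the
genus appears in \cite{Ch}.  Discrete forms of the conjecture are
studied in \cite{Co,BW}.

Section~\ref{way} places the results among the known theorems on
minimal fillings and derives Corollary~\ref{collar}.
Section~\ref{outline} outlines the proofs.  The function space in
which we work is described in Section~\ref{zigzags}, and the
projection is constructed in Section~\ref{balance}.
Theorems~\ref{main} and~\ref{caps} are proved in Sections~\ref{step1}
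and~\ref{step2}.  The appendices contain standard facts on Jacobians
and one numerical estimate.

\section{By way of caps}
\label{way}

A Riemannian manifold with boundary is a \emph{minimal filling} if no
filling of its boundary distance function has smaller volume.  It is
conjectured that all simple manifolds are minimal fillings
\cite[Conjecture~1.6]{Iv2}.  Caps of radius less than $\pi/2$ are
simple.  Ivanov \cite{Iv1} proved the conjecture for surfaces when the
competitor is a disk.  For competitors of arbitrary genus, D.~Burago
and Ivanov proved it for metrics close to a flat one \cite{BI1} or to
a hyperbolic one \cite{BI2}.  After rescaling, \cite{BI1} applies to
caps of sufficiently small radius.  We know of no earlier result for
caps of a specified radius.

\begin{question}
\label{allcaps}
Does Theorem~\ref{caps} hold for every radius $\rho<\pi/2$?
\end{question}

The projection along meridians from the equator to a parallel does not
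increase distances.  A filling of $S^1$ is therefore also a filling of
the boundary of each cap of radius $\rho<\pi/2$.  Hence a positive
answer would imply Conjecture~\ref{fac}.  Corollary~\ref{collar} is a
partial result of this kind.

\begin{proof}[Proof of Corollary~\ref{collar}]
The complement of the collar in the hemisphere is a cap $D$ of radius
$\arccos\frac13$.  Let $X'$ be the complement of the collar in $X$, so
that $\partial X'=\partial D$.  Given distinct $a,b\in\partial D$,
extend the geodesic segment $[a,b]\subset D$ in both directions to the
equator.  The two added arcs lie in the collar, end at opposite points
of $S^1$, and have total length $\pi-\dist(a,b)$.  Since $X$ is a
filling, $\dist_{X'}(a,b)\geq\dist(a,b)$.  Thus $X'$ is a filling of
$\partial D$, and Theorem~\ref{caps} applies.
\end{proof}

Our general scheme is that of \cite{BI1,BI2}, which is related to the
barycenter method of G.~Besson, G.~Courtois and S.~Gallot \cite{BCG}.
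One maps the filling to a function space by distance functions,
projects to the model by averaging over directions, and corrects the
projection by a compression depending on the $L^2$ distance to the
model.  The space $E$ and the density $\mu$ used below also appear in
\cite{Z1}.  What we add is an exact formula for the error of the
projection in the case of the hemisphere, a global bound for this
error, and an explicit compression.

\section{Outline of the proofs}
\label{outline}

Distances to the points of the equator turn each point of a filling
into a $1$-Lipschitz function $u$ on $S^1$.  We assign to $u$ the
point $P(u)$ of the hemisphere whose own function differs from $u$ by
a remainder $q$ with no first harmonic.  Here harmonics are taken with
respect to the visual angle at $P(u)$.

\medskip
{\bf Step 1:} The Jacobian of the resulting map from the filling to
the hemisphere is at most $1/(1-\sigma^2)$, where $\sigma$ is
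proportional to the third harmonic of $q$.  The Lipschitz condition on
$u$ forces $\sigma<0.3$, with a better bound near the pole.
Integration over the hemisphere gives Theorem~\ref{main}.

\medskip
{\bf Step 2:} We move $P(u)$ toward the pole by an amount depending on
the $L^2$ norm of $q$.  The new map has Jacobian at most $1$, and it
is still the identity on the cap of radius $\arccos\frac13$.  This
gives Theorem~\ref{caps}.

\section{The hemisphere among zigzags}
\label{zigzags}

Let $S^2_+$ be the open northern hemisphere.  We identify $S^1$ with
the equator and write $\dist$ for spherical distance.  Put
\[
E=\{u\colon S^1\to\R \;:\; \Lip u\leq1,\
u(\alpha+\pi)=-u(\alpha)\},
\]
and let $E^\circ\subset E$ consist of the functions with $\Lip u<1$.
A point $x$ of the closed hemisphere defines an element $U_x\in E$ by
\[
U_x(\alpha)=\tfrac\pi2-\dist(x,\alpha).
\]

For $x\in S^2_+$ of colatitude $\rho$ and longitude $\varphi$, we set
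\[
h=\cos\rho,\qquad k=\sin\rho,\qquad r=\tan(\rho/2).
\]
Thus $kr=1-h$ and $r^2=(1-h)/(1+h)$, and the area element of the
sphere is $dh\,d\varphi$.

Let $v=\nabla_xU_x(\alpha)$ be the unit vector at $x$ which points
toward $\alpha$.  Away from the pole we write
$v=(\cos\theta,\sin\theta)$ in the orthonormal frame
$e_1=\partial_\rho$, $e_2=k^{-1}\partial_\varphi$.  At the pole we
take $\theta=\alpha$.  A prime denotes $d/d\alpha$ and a dot denotes
$d/d\theta$, with $x$ fixed.  We abbreviate $U=U_x$ and $\mu=\theta'$.

\begin{lemma}
\label{formulas}
We have
\begin{equation}
\label{trig}
U'=-k\sin\theta,\qquad \tan U=\frac kh\cos\theta,\qquad
\mu=\frac h{\cos^2U}=\frac{1-k^2\sin^2\theta}{h}.
\end{equation}
For fixed $\alpha$ and a tangent vector $z$ at $x$,
\begin{align}
\label{gradmu}
\nabla\log\mu&=\frac kh(\cos2\theta,\sin2\theta),\\
\label{gradmuv}
\frac{\nabla_z(\mu v)}{\mu}&=\frac{dh(z)}h\,v
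+\tan U\,\bigl(3(v\cdot z)v-z\bigr).
\end{align}
\end{lemma}

\begin{proof}
Put $\beta=\alpha-\varphi$.  Differentiating $\sin U=k\cos\beta$ in
$x$ gives
\[
\cos U\,(\cos\theta,\sin\theta)=(h\cos\beta,\sin\beta),
\]
and \eqref{trig} follows.  Next,
$\nabla\log\mu=\nabla h/h+2\tan U\,v$ and $\nabla h=-ke_1$, which
gives \eqref{gradmu}.  The Hessian of a spherical distance function
gives $\nabla_zv=-\tan U\,(z-(v\cdot z)v)$, whence \eqref{gradmuv}.
\end{proof}

The map $\alpha\mapsto\theta$ is a diffeomorphism of the circle which
commutes with the shift by $\pi$.  We denote the visual average at $x$
by
\[
\av{f}=\frac1{2\pi}\int_0^{2\pi}f\,d\theta
=\frac1{2\pi}\int_0^{2\pi}f\mu\,d\alpha .
\]
Since $\av1=1$, formula \eqref{trig} yields
\begin{equation}
\label{energy}
\frac1{2\pi}\int_0^{2\pi}(1-k^2\sin^2\theta)\,d\alpha=h.
\end{equation}

\begin{definition}
For $u\in E$, define a vector field on $S^2_+$ by
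\[
W_u(x)=-2\av{qv},\qquad\text{where } q=u-U_x .
\]
A zero of $W_u$ is called a \emph{balance point} of $u$.
\end{definition}

Let $q_n=\av{qe^{-in\theta}}$.  The coefficients with even $n$ always
vanish, and $x$ is a balance point exactly when $q_{\pm1}=0$.  At a
balance point we put
\begin{equation}
\label{sigmaQ}
\sigma=\frac{3k}{2h}\,|q_3|,\qquad Q=\av{q^2}.
\end{equation}

\begin{example}
Each $x\in S^2_+$ is a balance point of $U_x$, with $\sigma=Q=0$.  The
functions furthest from this model are zigzags, with slopes $\pm1$.
For instance, let $u\in E$ have derivative
$-\operatorname{sgn}\sin3\alpha$.  The pole is a balance point of $u$,
and there $\frac3{2h}|q_3|=\frac1\pi\approx0.318$.  This accounts for
the constant $0.32$ in Proposition~\ref{pick} below.
\end{example}

\section{Finding a balance point}
\label{balance}

\begin{lemma}
\label{derivative}
At a balance point of $u\in E$ we have $\nabla W_u=I-S$, where $S$ is
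symmetric with eigenvalues $\pm\sigma$.
\end{lemma}

\begin{proof}
We differentiate $W_u=\frac1\pi\int(U-u)\mu v\,d\alpha$.  The
derivative of $U$ contributes $2\av{v\otimes v}=I$.  For the
derivative of $\mu v$ we use \eqref{gradmuv}.  At a balance point
$\av{qv}=0$, and hence $\av{q\tan U}=0$ by \eqref{trig}.  What remains
is $-S$, where
\[
S=6\av{q\tan U\;v\otimes v}.
\]
This operator is symmetric and has trace zero.  It vanishes at the
pole, and elsewhere
\[
S_{11}-iS_{12}=\frac{3k}h\av{q\cos\theta\,e^{-2i\theta}}
=\frac{3k}{2h}\,q_3 .\qedhere
\]
\end{proof}

The next estimate is the main ingredient of the paper.  Its proof
converts a bounded function into a holomorphic self-map of the disk, a
device familiar from the Markov moment problem \cite{KN}.

\begin{proposition}
\label{pick}
At a balance point of any $u\in E$,
\begin{equation}
\label{sigmabar}
\sigma\leq\bar\sigma(k):=0.32\,k-0.025\,k^3 .
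\end{equation}
In particular, $\sigma<0.3$.
\end{proposition}

\begin{proof}
We may assume $k>0$.  Since $k=2r/(1+r^2)$, formula \eqref{trig} says
that $\mu=M(e^{i\theta})$, where
\[
M(\zeta)=\frac{(1+r^2\zeta^2)(1+r^2\zeta^{-2})}{1-r^4}.
\]
As $\dot q$ is bounded and $q_1=0$, the odd function
$G(\zeta)=2\sum_{n\geq3}nq_n\zeta^n$ lies in the Hardy space $H^2$ of
the unit disk, and $\im G=-\dot q$ on the unit circle.  Its zero at
the origin cancels the pole of $M$.  Therefore
\[
F(\zeta)=k\zeta+M(\zeta)G(\zeta)
\]
is also an odd function in $H^2$.  Almost everywhere on the circle,
\[
\im F=k\sin\theta-\mu\dot q=-U'-q'=-u' .
\]
By the Poisson formula and the maximum principle, $|\im F|<1$ in the
disk.  Using $M(ir)=0$ and $r^2/(1-r^4)=k^2/(4h)$, we find
\[
F(ir)=i(1-h),\qquad F'(0)=k(1+s),\qquad
\text{where } s=\frac{3k}{2h}q_3 .
\]

The function $\tanh(\pi F/4)$ is an odd holomorphic self-map of the
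disk.  By the Schwarz lemma it equals $\zeta\,b(\zeta^2)$, with $b$
holomorphic and $|b|\leq1$.  We know two values of $b$:
\[
b(0)=\frac{\pi k}4(1+s),\qquad
b(-r^2)=a:=\frac1r\tan\frac{\pi(1-h)}4 .
\]
The second of them does not depend on $u$.  The Schwarz--Pick lemma
gives $|b(0)-a|\leq r^2|1-a\,b(0)|$, which is equivalent to
\[
\left|b(0)-\frac{a(1-r^4)}{1-a^2r^4}\right|
\leq\frac{r^2(1-a^2)}{1-a^2r^4}.
\]
Put $t=\pi h/2$.  Substituting $ar=\cos t/(1+\sin t)$ and
$r=k/(1+h)$, we obtain
\begin{equation}
\label{disk}
\left|1+s-\frac{8h\cos t}{\pi k^2(\sin t+h)}\right|
\leq\frac4{\pi k}\cdot\frac{\sin t-h}{\sin t+h}.
\end{equation}
Since $\sigma=|s|$, this bounds $\sigma$ by an explicit function of
$k$.  In Appendix~\ref{numerics} we check that the function is at most
$\bar\sigma(k)$.  Finally, $\bar\sigma$ increases on $[0,1]$ and
$\bar\sigma(1)=0.295$.
\end{proof}

\begin{proposition}
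\label{projection}
Every $u\in E^\circ$ has exactly one balance point $P(u)$.  Near each
point of $E^\circ$, the map $P$ is the restriction of a smooth map
defined on an open subset of $L^2(S^1)$, with differential
\begin{equation}
\label{dP}
dP(\xi)=2(I-S)^{-1}\av{\xi v}.
\end{equation}
Moreover, $P(U_x)=x$ for all $x\in S^2_+$.
\end{proposition}

\begin{proof}
Integration by parts and \eqref{energy} give
\begin{equation}
\label{radial}
W_u\cdot e_1=2\av{\dot q\sin\theta}
=2r+\frac1\pi\int_0^{2\pi}u'\sin\theta\,d\alpha .
\end{equation}
This is positive when $r>\Lip u$.  Hence all zeros of $W_u$ lie inside
a cap on whose boundary $W_u$ points outward.  At each zero,
$\det\nabla W_u=1-\sigma^2>0$ by Lemma~\ref{derivative} and
Proposition~\ref{pick}.  So each zero is nondegenerate of index $+1$,
and by the Poincar\'e--Hopf theorem there is exactly one.

The formula for $W_u(x)$ defines a smooth function of
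$(u,x)\in L^2(S^1)\times S^2_+$.  The implicit function theorem
provides a smooth local solution with differential \eqref{dP}.  By
uniqueness, it agrees with $P$ on $E^\circ$.  The last assertion also
follows from uniqueness.
\end{proof}

\section{Proof of the area bounds: Step 1}
\label{step1}

Let $D$ be the cap of radius $\rho_0\leq\pi/2$ about the pole, and let
$X$ be a filling of $\partial D$.  For $m\in X$ and $\alpha\in S^1$,
put
\[
\begin{aligned}
f_m(\alpha)&=\min_{p\in\partial D}
\bigl(\dist_X(m,p)+\dist(p,\alpha)\bigr),\\
u_m(\alpha)&=\tfrac12\bigl(f_m(\alpha+\pi)-f_m(\alpha)\bigr).
\end{aligned}
\]

\begin{lemma}
\label{embed}
We have $u_m\in E$ and $\Lip u_m\leq\sin\rho_0$.  For each $\alpha$,
the function $m\mapsto u_m(\alpha)$ is $1$-Lipschitz.  If
$m\in\partial X$, then $u_m=U_m$.
\end{lemma}

\begin{proof}
For $p\in\partial D$, the function $\dist(p,\cdot)$ is
$\sin\rho_0$-Lipschitz on $S^1$, by \eqref{trig} if $\rho_0<\pi/2$ and
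trivially otherwise.  Taking minima preserves Lipschitz bounds in
either variable.  If $m\in\partial X$, the filling condition and the
triangle inequality give $f_m(\alpha)=\dist(m,\alpha)$.
\end{proof}

Fix $0<\lambda\leq1$ with $\lambda\sin\rho_0<1$, and define
\[
\Phi\colon X\to S^2_+,\qquad\Phi(m)=P(\lambda u_m).
\]
This map is Lipschitz by Proposition~\ref{projection}.  At almost
every $m$, the map $m\mapsto\lambda u_m$ has a differential $\xi$,
which is a family of covectors $\xi(\alpha)\in T_m^*X$ of norm at most
$1$, see Lemma~\ref{bessel}.  By \eqref{dP}, the components of $d\Phi$
in an orthonormal frame are
\begin{equation}
\label{eta}
\eta_j=\av{\phi_j\xi},\qquad\text{where }
(\phi_1,\phi_2)=2(I-S)^{-1}v .
\end{equation}
The Gram matrix $\bigl(\av{\phi_i\phi_j}\bigr)$ equals $2(I-S)^{-2}$.
Hence
\begin{equation}
\label{gram}
\det\bigl(\av{\phi_i\phi_j}\bigr)=\frac4{(1-\sigma^2)^2},\qquad
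\av{\phi_2^2}\leq\frac2{(1-\sigma)^2}.
\end{equation}
Lemma~\ref{bessel} and Proposition~\ref{pick} now give
\begin{equation}
\label{jac}
\Jac\Phi=|\eta_1\wedge\eta_2|\leq\frac1{1-\sigma^2}
\leq\frac1{1-\bar\sigma(k)^2},
\end{equation}
where $k$ is evaluated at $\Phi(m)$.

\begin{proof}[Proof of Theorem~\ref{main}]
Here $\rho_0=\pi/2$.  Given $0<\rho<\pi/2$, choose
\[
\lambda=\frac{\pi(1-\cos\rho)}{2\rho}.
\]
Then $\lambda<1$, because $1-\cos\rho$ is strictly convex on
$[0,\pi/2]$.

We claim that $\Phi$ sends $m\in\partial X=S^1$ to the point $x$ of
colatitude $\rho$ and longitude $m$.  Let $u=\lambda U_m$.  At $x$ the
remainder $q$ is an even function of $\theta$, so $W_u\cdot e_2=0$.
Furthermore $u'=-\lambda\operatorname{sgn}\sin\theta$, and
$\int k|\sin\theta|\,d\alpha=\int|U_x'|\,d\alpha=4\rho$.  By
\eqref{radial},
\[
W_u\cdot e_1=\frac2k\Bigl(1-h-\frac{2\lambda\rho}\pi\Bigr)=0,
\]
which proves the claim.

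By Lemma~\ref{degree}, the image of $\Phi$ contains the cap of radius
$\rho$.  The area formula and \eqref{jac} give
\[
\area(X)\geq\int_X\bigl(1-\bar\sigma(k)^2\bigr)\Jac\Phi
\geq2\pi\int_{\cos\rho}^1\bigl(1-\bar\sigma(k)^2\bigr)\,dh .
\]
Now let $\rho\to\pi/2$.  The integrals of $k^2$, $k^4$, $k^6$ over
$0\leq h\leq1$ are $\frac23$, $\frac8{15}$, $\frac{16}{35}$.
Therefore
\[
\int_0^1\bar\sigma(k)^2\,dh
=0.1024\cdot\tfrac23-0.016\cdot\tfrac8{15}
+0.000625\cdot\tfrac{16}{35}<0.0601,
\]
and $\area(X)>2\pi\cdot0.9399>5.9$.
\end{proof}

\section{Proof of the area bounds: Step 2}
\label{step2}

We first need a bound for the whole remainder $q$.

\begin{lemma}
\label{Qbound}
At a balance point of any $u\in E$, we have $Q\leq0.3\,h^2$.
\end{lemma}

\begin{proof}
Since $u'$ and $U'$ take values in $[-1,1]$,
\[
|q'|=|u'-U'|\leq1-u'U'=1-U'^2-U'q' .
\]
We integrate over $\alpha$.  The last term contributes a multiple of
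$\av{\dot q\sin\theta}=0$.  Thus $\av{|\dot q|}\leq h$, by
\eqref{energy}.

For $|\theta|\leq\pi$ we have
$\sum_{n\text{ odd}}n^{-2}e^{in\theta}=\frac\pi2(\frac\pi2-|\theta|)$.
As $q_{\pm1}=0$, we may alter the first harmonic of this kernel in
Parseval's identity.  Hence
\[
Q=\frac1{4\pi^2}\iint K(\theta_1-\theta_2)\,
\dot q(\theta_1)\dot q(\theta_2)\,d\theta_1d\theta_2
\leq h^2\max|K|,
\]
where
$K(\theta)=\frac\pi2\bigl(\frac\pi2-|\theta|-1.38\cos\theta\bigr)$.
The extreme values of the expression in parentheses are
$\pm(\frac\pi2-1.38)$ and $\pm(z-\arctan z)$, with
$z=\sqrt{1.38^2-1}$.  All of them are less than $0.1909$ in absolute
value, so $\max|K|<0.3$.
\end{proof}

Now let $\rho_0\leq\arccos\frac13$, and take $\lambda=1$ in the
definition of $\Phi$.  We regard $h$, $k$, $\varphi$, $\sigma$ and $Q$
as functions on $X$, evaluated for $u_m$ at its balance point
$\Phi(m)$.  Put
\[
\delta=\max\bigl(h-\tfrac13,0\bigr),\qquad
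\ell=\tfrac32\bigl(\tfrac23-\delta\bigr)^2,\qquad
Y=\ell Q,\qquad R=\sqrt{\delta^2+Y}.
\]
By Lemma~\ref{Qbound} we have $\sqrt Y\leq\frac23-\delta$, and so
$\delta\leq R\leq\frac23$.  Let $\Psi(m)\in S^2_+$ be the point of
height $\frac13+R$ and longitude $\varphi$.

The map $\Psi$ is continuous.  This includes the points where $h=1$,
since $\frac13+R\geq h$.  On $\partial X$ we have $Q=0$ and
$h\geq\frac13$, so $\Psi$ is the identity there.  On the open set
\[
O=\{m\in X: 0<R<\tfrac23\}
\]
we have $h<1$, and $\Psi$ is locally Lipschitz.

\begin{lemma}
\label{jacpsi}
At almost every point of $O$, either $Y=0$ and $\Jac\Psi\leq1$, or
$Y>0$ and
\begin{equation}
\label{jacpsi2}
(\Jac\Psi)^2\leq
\frac{c^2+\dfrac{\ell}{2k^2}(1+\sigma)^2\,Y}
{(\delta^2+Y)(1-\sigma^2)^2},
\end{equation}
where, for some $\gamma\in[-1,1]$,
\[
c=\begin{cases}
-\dfrac{\gamma Y}{2h}&\text{if }h\leq\frac13,\\[2ex]
\delta-\dfrac Y{1-h}-\dfrac{\gamma Y}{2h}&\text{if }h>\frac13.
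\end{cases}
\]
\end{lemma}

\begin{proof}
We use \eqref{eta} in the frame $e_1,e_2$, so that $dh=-k\eta_1$ and
$d\varphi=\eta_2/k$.  In differentiating
$Q=\frac1{2\pi}\int(u-U)^2\mu\,d\alpha$, the variation of $U$
contributes nothing because $\av{qv}=0$.  By \eqref{gradmu},
\[
dQ=2\av{q\xi}+\frac kh
\bigl(\av{q^2\cos2\theta}\,\eta_1+\av{q^2\sin2\theta}\,\eta_2\bigr).
\]
Write $\av{q^2\cos2\theta}=\gamma Q$ with $|\gamma|\leq1$.  From
$R\,dR=\delta\,d\delta+\frac12Q\,d\ell+\frac12\ell\,dQ$ we obtain
\[
R\,dR\wedge d\varphi=\av{\psi\xi}\wedge\av{\phi_2\xi},
\qquad\text{where }\psi=-c\,\phi_1+\frac\ell k\,q .
\]
Here we have used that $d\delta=d\ell=0$ almost everywhere on
$\{h\leq\frac13\}$.

The functions $\phi_1,\phi_2$ are first harmonics, so they are
orthogonal to $q$.  By \eqref{gram}, the Gram determinant of $\psi$
and $\phi_2$ is at most
\[
\frac{4c^2}{(1-\sigma^2)^2}
+\frac{\ell^2Q}{k^2}\cdot\frac2{(1-\sigma)^2}.
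\]
Since $\Jac\Psi=|dR\wedge d\varphi|$, Lemma~\ref{bessel} gives
\eqref{jacpsi2}, whether or not $Y>0$.  If $Y=0$, then $q=0$,
$\sigma=0$ and $c=\delta$, so the right side equals $1$.
\end{proof}

\begin{lemma}
\label{contract}
We have $\Jac\Psi\leq1$ almost everywhere on $O$.
\end{lemma}

\begin{proof}
We may assume $Y>0$.  By \eqref{jacpsi2} and the inequality
$(1-\sigma^2)^2\geq1-2\sigma^2$, it is enough to prove that
\begin{equation}
\label{goal}
T+\frac\ell{2k^2}(1+\sigma)^2\leq(1-\sigma^2)^2,
\qquad\text{where }T=\frac{c^2-\delta^2+2\sigma^2\delta^2}Y .
\end{equation}
Put $y=Q/h^2$.  Then $y\leq0.3$ by Lemma~\ref{Qbound}.

Suppose first that $h\leq\frac13$.  Then $\delta=0$, $\ell=\frac23$
and $k^2\geq\frac89$.  Hence $T\leq y/6\leq0.05$.  Since $\sigma<0.3$,
the left side of \eqref{goal} is at most
$0.05+\frac38\cdot1.69<0.7$, and the right side exceeds $0.8$.

Now suppose that $\frac13<h<1$, so that $\ell=\frac32(1-h)^2$.  Here
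$\sigma\leq\bar\sigma(\sqrt8/3)<\frac27$, and the right side of
\eqref{goal} exceeds $0.84$.  Put $w=3\delta/(2h)\in(0,1)$.  Then
\[
1-h=2h(1-w),\qquad1+h=2h(2-w).
\]
As $(2-w)(1+w)\geq2$, we get
\begin{equation}
\label{penalty}
\frac\ell{2k^2}(1+\sigma)^2
\leq\frac34\cdot\frac{1-w}{2-w}\cdot\frac{81}{49}
\leq0.62\,(1-w^2).
\end{equation}

Put $\nu=2|q_3|^2/Q\in[0,1]$.  By \eqref{sigmaQ} we have
$\sigma^2=\frac98k^2\nu y$, so Proposition~\ref{pick} gives
$\nu y<0.1$.  Write $c=\delta-tY/(1-h)$, where
\[
t=1+\gamma(1-w)\in[w,2-w].
\]
Substituting $Y=\frac32(1-h)^2h^2y$ and $\delta=\frac23wh$, we find
\[
T=\frac32\,t^2h^2y+\frac{2w}{3(1-w)}\bigl(w(2-w)\nu-t\bigr).
\]
This is a convex function of $t$, so we need only consider the two
endpoints.  At $t=w$,
\[
\begin{aligned}
T&=w^2\Bigl(\frac32h^2y+\frac23\nu-\frac{2(1-\nu)}{3(1-w)}\Bigr)\\
&\leq w^2\Bigl(\frac32\nu y+\frac23
+(1-\nu)\Bigl(\frac32y-\frac43\Bigr)\Bigr)\leq0.82\,w^2 .
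\end{aligned}
\]
At $t=2-w$ we use $\nu\leq1$ and
$(1+h)^2=\frac{16}9+\delta(h+\frac73)\leq\frac{16}9+\frac{20}9w$.
This gives
\[
T\leq\frac38(1+h)^2y-\frac23w(2-w)
\leq0.2+\frac w4-\frac{2w}3\leq0.2 .
\]
In both cases, \eqref{penalty} shows that the left side of
\eqref{goal} is at most $0.82$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{caps}]
By Lemma~\ref{degree}, the image of $\Psi$ contains $D$.  An interior
point of $D$ other than the pole has height strictly between $\frac13$
and $1$, so its preimages lie in $O$.  The area formula and
Lemma~\ref{contract} give
\[
\area(D)\leq\int_O\Jac\Psi\leq\area(X).\qedhere
\]
\end{proof}

\appendix

\section{Jacobians and degree}
\label{standard}

The following two facts are standard, compare \cite{BI1,CLZ}.

\begin{lemma}
\label{bessel}
Let $m\mapsto u_m$ be a map from a compact Riemannian surface to $E$,
such that $m\mapsto u_m(\alpha)$ is $1$-Lipschitz for each $\alpha$.
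As a map to $L^2(S^1)$, it is Lipschitz and differentiable almost
everywhere.  Its differential $\xi$ satisfies $|\xi(\alpha)|\leq1$ for
almost all $\alpha$.  For the visual average at any point of $S^2_+$,
and any $\psi_1,\psi_2\in L^2(S^1)$,
\[
\bigl|\av{\psi_1\xi}\wedge\av{\psi_2\xi}\bigr|^2
\leq\tfrac14\det\bigl(\av{\psi_i\psi_j}\bigr).
\]
\end{lemma}

\begin{proof}
By the theorems of Rademacher and Fubini, at almost every $m$ the
function $m\mapsto u_m(\alpha)$ is differentiable for almost all
$\alpha$.  Dominated convergence then gives differentiability in
$L^2$.

The two sides of the inequality transform in the same way under linear
changes of the pair $\psi_1,\psi_2$.  We may therefore assume that the
pair is orthonormal.  By Bessel's inequality,
\[
\bigl|\av{\psi_1\xi}\wedge\av{\psi_2\xi}\bigr|
\leq\tfrac12\bigl(|\av{\psi_1\xi}|^2+|\av{\psi_2\xi}|^2\bigr)
\leq\tfrac12\av{|\xi|^2}\leq\tfrac12 .\qedhere
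\]
\end{proof}

\begin{lemma}
\label{degree}
Let $X$ be a compact surface and $D\subset S^2_+$ a cap.  If a
continuous map $X\to S^2_+$ takes $\partial X$ homeomorphically onto
$\partial D$, then its image contains $D$.
\end{lemma}

\begin{proof}
The class of $\partial X$ vanishes in $H_1(X;\Z_2)$.  On the other
hand, for each interior point $x$ of $D$, the class of $\partial D$ is
nonzero in $H_1(S^2_+\setminus\{x\};\Z_2)$.
\end{proof}

\section{The size of the Schwarz--Pick disk}
\label{numerics}

We deduce \eqref{sigmabar} from \eqref{disk}.  Recall that
$t=\pi h/2$, and put $\kappa=k^2=1-h^2$.  By Euler's product for the
sine,
\[
\Sigma:=\frac{\sin t}h
=\frac\pi2\prod_{n\geq1}\Bigl(1-\frac1{4n^2}+\frac\kappa{4n^2}\Bigr)
=\sum_{n\geq0}c_n\kappa^n,\qquad c_n\geq0 .
\]
Expansion at $h=1$ gives $c_0=1$ and $c_1=\frac12$.  Letting $h\to0$
gives $\sum c_n=\pi/2$.  Consequently
\begin{equation}
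\label{Sigma}
\Sigma\leq1+\tfrac12k^2+0.071\,k^4 .
\end{equation}
The function $\cos t$ vanishes at $\kappa=0$, and its derivative in
$\kappa$ is $\frac\pi4\Sigma$.  Therefore
\[
\Sigma+1-\frac{8\cos t}{\pi\kappa}
=\sum_{n\geq2}\frac{n-1}{n+1}\,c_n\kappa^n .
\]
This sum is nonnegative.  It is at most $\kappa^2$ times its value at
$\kappa=1$, which is $\frac\pi2+1-\frac8\pi<0.025$.  Thus \eqref{disk}
implies
\[
\sigma\leq\frac{\frac4{\pi k}(\Sigma-1)+0.025\,k^4}{\Sigma+1}.
\]
The right side increases with $\Sigma$, so \eqref{Sigma} gives
\[
\frac\sigma k\leq
\frac{0.64+0.091\,k^2+0.025\,k^3}{2+0.5\,k^2+0.071\,k^4}.
\]
Finally, for $0\leq k\leq1$,
\[
\begin{aligned}
(0.32-0.025\,k^2)(2+0.5\,k^2+0.071\,k^4)
&\geq0.64+0.11\,k^2+0.008\,k^4\\
&\geq0.64+0.091\,k^2+0.027\,k^3,
\end{aligned}
\]
where the second line uses $k^2\geq k^3$ and $k^2+k^4\geq2k^3$.  Hence
$\sigma/k\leq0.32-0.025\,k^2$, which is \eqref{sigmabar}.

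\end{document}
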